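\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Outliers inside the bulk]{Outliers inside the bulk of the non-backtracking spectrum for sparse block models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the degree-corrected stochastic block model with bounded mean degree. It is known that each community direction above the Kesten--Stigum threshold creates an eigenvalue of the non-backtracking matrix outside the disk containing the bulk. Dall'Amico, Couillet, and Tremblay predicted that it also creates a real eigenvalue inside this disk. We prove the prediction all the way down to the threshold, and we show that the rest of the real diameter of the disk is free of eigenvalues, apart from neighborhoods of its endpoints and of $[-1,1]$. We also determine the outliers of the Bethe Hessian at every parameter $|r|>1$. In particular, its eigenvectors detect communities down to the threshold, as conjectured by Saade, Krzakala, and Zdeborov\'a. The proofs apply the eigenvalue criterion for low-rank perturbations to one edge at a time.
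\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper studies the isolated eigenvalues which a hidden partition creates in the spectrum of a sparse random graph. We first introduce the two matrices and the random graph model in question.

Consider a graph on $[n]:=\{1,\dots,n\}$ with adjacency matrix $A$ and diagonal matrix of degrees $D$. Its \emph{non-backtracking matrix} $B$ is indexed by the oriented edges, with $B_{(i,j),(k,l)}=1$ if $j=k$ and $l\ne i$, and $0$ otherwise. Its \emph{Bethe Hessian} with parameter $r\in\R$ is
\[ H(r):=(r^2-1)I-rA+D. \]
A real number $r$ with $|r|>1$ is an eigenvalue of $B$ exactly when $H(r)$ is singular. We write $\lambda_1(M)\le\dots\le\lambda_n(M)$ for the eigenvalues of a symmetric matrix $M$. An event holds \emph{with high probability} if its probability tends to one as $n\to\infty$. The remaining notation is collected in Section \ref{sec:prelim}.

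\subsection{Sparse block models}

\begin{definition}[Sparse block model]\label{def:model}
Fix a probability vector $\pi$ on $[q]$ and a symmetric $q\times q$ matrix $P$, both with positive entries, such that $\alpha:=\sum_bP_{ab}\pi_b$ does not depend on $a$. Fix a random variable $w$ with mean one and values in a compact subset of $(0,\infty)$. Give each $i\in[n]$ a label $\sigma_i$ with law $\pi$ and a weight $w_i$ with the law of $w$, all independent. Conditionally on these, join each pair $i\neq j$ independently with probability
\[ \bar A_{ij}:=w_iw_jP_{\sigma_i\sigma_j}/n. \]
We call $d:=\alpha\E w^2$ the \emph{branching number}, and we assume $d>1$.
\end{definition}

The case $w=1$ is the usual stochastic block model, and $q=w=1$ gives the Erd\H{o}s--R\'enyi graph. The stochastic matrix $(P_{ab}\pi_b/\alpha)$ is reversible. Let $1=\theta_1>\theta_2\ge\dots\ge\theta_q>-1$ be its eigenvalues, with real eigenvectors $\varphi_k$ orthonormal in $L^2(\pi)$. With the diagonal of $\bar A$ defined by the same formula,
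\begin{equation}\label{eq:Abar}
\bar A=\alpha\sum_{k=1}^q\theta_kx_kx_k\T,\qquad x_k:=n^{-1/2}\bigl(w_i\varphi_k(\sigma_i)\bigr)_{i\in[n]}.
\end{equation}
The direction $x_k$ is \emph{above the Kesten--Stigum threshold} if $d\theta_k^2>1$. The following result was predicted in \cite{K+} and proved for $w=1$ by Bordenave, Lelarge, and Massouli\'e.

\begin{theorem}[Outliers outside the bulk; \cite{BLM,GLM,SM}]\label{thm:BLM}
For each $k$ with $d\theta_k^2>1$, the matrix $B$ has an eigenvalue converging in probability to $d\theta_k$. With high probability, all other eigenvalues have modulus at most $\sqrt d+o(1)$.
\end{theorem}

Theorem \ref{thm:BLM}, which we will not use, says nothing about the interior of the disk. On the basis of heuristic arguments and simulations, Dall'Amico, Couillet, and Tremblay \cite{DCT1,DCT2} predicted that each outlier $d\theta_k$ has a real partner $1/\theta_k+o(1)$ inside the bulk, and they built a clustering algorithm on this prediction. Coste and Zhu \cite{CZ} proved it for two communities when the mean degree grows faster than $\log n$. In that regime the degrees concentrate, and the graph can be compared with a regular graph, whose non-backtracking eigenvalues come in exact pairs. No such comparison is available when the mean degree is bounded. To the best of our knowledge, this case, which is the one in the original prediction, has remained open.

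\subsection{The Bethe Hessian}

Saade, Krzakala, and Zdeborov\'a \cite{SKZ} proposed replacing $B$ by the symmetric matrices $H(\pm\sqrt d)$. They conjectured that the negative eigenvalues of these matrices count the directions above the threshold, and that the corresponding eigenvectors are correlated with the communities. For $w=1$, Stephan and Zhu \cite{SZ} proved the counting statement for the negative outliers when $d\ge2$. They proved the eigenvector statement for sufficiently large $d$, and they located the outliers when $d\to\infty$. Mohanty, Raghavendra, and Wu \cite{MRW} used the Bethe Hessian as one step in a robust recovery algorithm. For outliers of other sparse or inhomogeneous ensembles, see \cite{GHLZ,Han} and references therein.

Our starting point is the approach of Coston, O'Rourke, and Wood \cite{COW} to products of iid matrices, which builds on \cite{BN,KY,Tao}. They linearize the problem, prove an isotropic limit law for the unperturbed resolvent, and read off the outliers from Sylvester's determinant identity. We follow the same plan. The main difficulty is to find an unperturbed matrix and to show that it is invertible, since we work inside the bulk of $B$.

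\section{Main results}

Throughout, the graph is a sparse block model as in Definition \ref{def:model}. Our first result identifies the unperturbed matrix.

\begin{theorem}[No outliers for the compensated Bethe Hessian]\label{thm:no}
Let $R\subset\R\setminus[-1,1]$ be compact. There is $\delta>0$ such that, with high probability,
\[ \lambda_1\bigl(H(r)+(r-r^{-1})\bar A\bigr)\ge-n^{-\delta}\qquad\text{for all }r\in R. \]
If in addition $R\subset(-\sqrt d,\sqrt d)$, the right-hand side can be replaced by $+n^{-\eps}$, for any fixed $\eps>0$.
\end{theorem}

Thus $H(r)$ is a bounded rank perturbation of an essentially nonnegative matrix. The directions which create outliers turn out to be
\[ J(r):=\{k\in[q]:1<r\theta_k<d\theta_k^2\}. \]

\begin{theorem}[Outliers of the Bethe Hessian]\label{thm:out}
Fix $r$ with $|r|>1$, and let $j:=|J(r)|$. There are constants $s_k,\omega_k>0$, $k\in J(r)$, with the following properties.
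\begin{enumerate}[label=(\roman*)]
\item The $j$ smallest eigenvalues of $H(r)$ converge in probability to the numbers $-s_k$. For every $\eps>0$, with high probability $\lambda_{j+1}(H(r))\ge-\eps$.
\item We have $s_k=s_l$ if $\theta_k=\theta_l$, and $s_k>s_l$ if $|\theta_k|>|\theta_l|$.
\item Let $\Pi_k$ be the spectral projection for the eigenvalues converging to $-s_k$. For $l,l'\in[q]$, the number $x_l\T\Pi_kx_{l'}$ converges in probability to $\omega_k$ if $l=l'$ and $\theta_l=\theta_k$, and to $0$ otherwise.
\end{enumerate}
\end{theorem}

\begin{remark}
Formulas for $s_k$ and $\omega_k$ appear in \eqref{eq:formulas}. The set $J(\sqrt d)\cup J(-\sqrt d)$ consists of exactly the directions above the threshold. Hence Theorem \ref{thm:out} proves the eigenvector conjecture of \cite{SKZ} for every $d>1$. The new content is the eigenvector statement, the limits $s_k$, and the full range of $r$. We claim no novelty for the number of outliers at $r=\pm\sqrt d$.
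\end{remark}

Theorem \ref{thm:out} does not decide the signs of the eigenvalues which tend to zero. Inside the bulk we can decide them, simultaneously in $r$.

\begin{theorem}[Exact count inside the bulk]\label{thm:count}
Let $R$ be a compact subset of $\{r\in\R:1<|r|<\sqrt d\}$ on which $r\theta_k\ne1$ for every $k$. With high probability, for all $r\in R$, the matrix $H(r)$ is invertible and has exactly $\#\{k:r\theta_k>1\}$ negative eigenvalues.
\end{theorem}

Lastly, we obtain the prediction of \cite{DCT1,DCT2}.

\begin{theorem}[Real eigenvalues inside the bulk]\label{thm:in}
Fix $\eps>0$. The following statements hold with high probability.
\begin{enumerate}[label=(\roman*)]
\item For each $k\ge2$ with $d\theta_k^2>1$, the matrix $B$ has at least $\#\{l:\theta_l=\theta_k\}$ real eigenvalues within $\eps$ of $1/\theta_k$, counted with algebraic multiplicity.
\item Every real eigenvalue $\lambda$ of $B$ with $1+\eps\le|\lambda|\le\sqrt d-\eps$ lies within $\eps$ of one of these points $1/\theta_k$.
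\end{enumerate}
\end{theorem}

For the Erd\H{o}s--R\'enyi graph, part (ii) says that $B$ has no real eigenvalue in this range.

\subsection{Outline}
Section \ref{sec:appl} gives an application and some open questions. Sections \ref{sec:prelim} and \ref{sec:overview} contain preliminary tools and an overview of the argument. In Section \ref{sec:iso} we state an isotropic limit law and deduce the main results from it. Its three parts are proved in Sections \ref{sec:least}, \ref{sec:tree}, and \ref{sec:conc}. The appendix records some standard inequalities.

\section{Applications and open questions}\label{sec:appl}

\subsection{Applications}
Take $w=1$ and uniform labels $\sigma_i=\pm1$, with edge probabilities $a/n$ inside the communities and $b/n$ between them. Then $d=(a+b)/2$ and $\theta_2=(a-b)/(a+b)$. Suppose $(a-b)^2>2(a+b)$. By Theorem \ref{thm:in}, $B$ has a real eigenvalue converging to $(a+b)/(a-b)$.

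Let $\psi$ be a unit eigenvector for $\lambda_2(H(\sqrt d))$ if $a>b$, and for $\lambda_1(H(-\sqrt d))$ if $a<b$. By Theorem \ref{thm:out}, $(\psi\T\sigma)^2/n\to\omega_2>0$. Draw independent signs $\hat\sigma_i$ whose means are the numbers $\sqrt n\psi_i/M$ truncated to $[-1,1]$. Truncation changes the average of $\sigma_i\sqrt n\psi_i/M$ by at most $M^{-2}$. Therefore
\[ \Bigl|\frac1n\sum_i\sigma_i\hat\sigma_i\Bigr|\ge\frac{\sqrt{\omega_2}}M-\frac1{M^2}-o(1) \]
with high probability, and the bound is positive for large $M$. When $(a-b)^2\le2(a+b)$, no estimator has positive overlap \cite{MNS}.

\subsection{Open questions}
Theorem \ref{thm:count} determines the net number of eigenvalues of $H(r)$ which cross zero near $1/\theta_k$. We do not exclude additional pairs of opposite crossings within $o(1)$ of this point, and this is why Theorem \ref{thm:in}(i) is stated as a lower bound. We also do not describe the real spectrum within $o(1)$ of $\pm1$ and $\pm\sqrt d$. Finally, it would be interesting to allow zero entries in $P$ and unbounded weights.

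\section{Preliminary tools and notation}\label{sec:prelim}

\subsection{Notation}
Inequalities between symmetric matrices refer to the positive semidefinite order, and scalars stand for multiples of the identity. We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_2$ for the Hilbert--Schmidt norm, and $e_1,\dots,e_n$ for the standard basis. The set $R$ is always a compact subset of $\R\setminus[-1,1]$. The positive constants $c,C$ may change from line to line. They depend only on $R$ and the model, unless a subscript indicates otherwise. We always take $n$ sufficiently large.

\subsection{Linearization}
The matrix $B$ linearizes the quadratic matrix polynomial $H(r)$.

\begin{proposition}[Ihara--Bass formula; \cite{Bass}]\label{prop:IB}
For a graph with $n$ vertices and $e$ edges, $\det(rI-B)=(r^2-1)^{e-n}\det H(r)$.
\end{proposition}

At a real zero of $\det H$, the number of negative eigenvalues of $H$ changes by at most the dimension of the kernel, which is at most the order of the zero. Consequently, if $H$ is invertible at both ends of an interval disjoint from $[-1,1]$, and the numbers of negative eigenvalues there differ by $m$, then $B$ has at least $m$ eigenvalues in the interval.

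\subsection{The edge process}
Condition on the labels and weights. For each pair $i<j$, let edges between $i$ and $j$ arrive during the time interval $[0,1]$ according to independent Poisson processes of rate
\[ p_{ij}:=\bar A_{ij}/(1-\bar A_{ij})\in[c/n,C/n]. \]
The multigraph at time $1$ is simple with probability $\prod_{i<j}e^{-p_{ij}}(1+p_{ij})\ge c$. Conditioned on being simple, it has the law in Definition \ref{def:model}. It therefore suffices to prove Theorems \ref{thm:no}, \ref{thm:out}, and \ref{thm:count} for this multigraph.

Let $A_t,D_t,H_t(r)$ be the matrices at time $t$, with edges counted with multiplicity. Put $b_k:=\alpha\theta_k/r$ and
\begin{equation}\label{eq:L}
h_t(r):=\frac{H_t(r)}{r^2-1},\qquad L_t(r):=h_t(r)+\frac tr\bar A=h_t(r)+t\sum_kb_kx_kx_k\T.
\end{equation}
We often omit $r$. Note that $L_0=I$, and that an edge $\{i,j\}$ adds $ENE\T$ to $L_t$, where $E:=(e_i\ e_j)$ and
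\begin{equation}\label{eq:N}
N:=\frac1{r^2-1}\begin{pmatrix}1&-r\\-r&1\end{pmatrix},\qquad N^{-1}=-\begin{pmatrix}1&r\\r&1\end{pmatrix}.
\end{equation}

\section{The eigenvalue criterion and an overview of the proof}\label{sec:overview}

We use the following symmetric form of the criterion in \cite[Lemma 5.1]{COW}.

\begin{lemma}[Eigenvalue criterion]\label{lem:crit}
Let $G>0$ be $n\times n$, let $V$ be $n\times k$, and let $M$ be a symmetric $k\times k$ matrix. Then
\[ \det(G^{-1}+VMV\T)=\det(G^{-1})\det(I+MV\T GV). \]
The number of negative (respectively, zero) eigenvalues of $G^{-1}+VMV\T$ equals that of $I+MV\T GV$. If there are no zero eigenvalues and $M$ is invertible, then
\[ (G^{-1}+VMV\T)^{-1}=G-GV(M^{-1}+V\T GV)^{-1}V\T G. \]
\end{lemma}
\begin{proof}
The matrix $G^{-1}+VMV\T$ is congruent to $I+G^{1/2}VMV\T G^{1/2}$. By Sylvester's determinant identity, $G^{1/2}VMV\T G^{1/2}$ and $MV\T GV$ have the same nonzero eigenvalues. The last assertion is the Woodbury formula.
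\end{proof}

We apply the lemma in two ways. With $V=(x_1\cdots x_q)$, it reduces the outliers of $h_1$ to the bilinear forms $x_k\T(L_1+z)^{-1}x_l$, as in \cite{COW}. With $V=E$, it shows that $L_t+z$ stays positive as the edges arrive.

To explain the second use, let $G=(L_t+z)^{-1}$ and $u_i=1-G_{ii}$. If $u_i,u_j\ge0$, the criterion shows that the edge $\{i,j\}$ cannot destroy positivity, whatever the value of $G_{ij}$. The resulting change in $G$ has two parts. The first is approximately $r^{-1}G(e_ie_j\T+e_je_i\T)G$, and its mean is cancelled by the term $t\bar A/r$ in $L_t$. The second is negative semidefinite. It makes the average of the $u_i$ grow at a relative rate of at least $cn^{-1}\tr G^2$. That average starts near $z$ and never exceeds $1$, so the time integral of $n^{-1}\tr G^2$ is $O(\log(1/z))$. This integral controls the growth of all higher traces, and hence of $\|G\|$. When $|r|<\sqrt d$, the average of the $u_i$ is eventually bounded below independently of $z$. The negative part is then strong enough to let us remove the shift $z$.

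Following a resolvent potential through successive low-rank updates is the idea of the barrier method \cite{BSS,SV}. Moving the spectral parameter in time is familiar from the method of characteristics; see, for example, \cite{vSW}.

\section{An isotropic limit law and the proofs of the main results}\label{sec:iso}

\begin{theorem}[Isotropic limit law]\label{thm:iso}
Let $R\subset\R\setminus[-1,1]$ be compact.
\begin{enumerate}[label=(\roman*)]
\item There is $\delta>0$ such that, with high probability, for all $t\in[0,1]$ and $r,r'\in R$, we have $L_t(r)\ge-2n^{-\delta}$ and
\begin{equation}\label{eq:cont}
\pm\bigl(L_t(r)-L_t(r')\bigr)\le C|r-r'|\bigl(L_t(r)+C\bigr).
\end{equation}
The bound \eqref{eq:cont} also holds with $h_t$ in place of $L_t$.
\item Fix $r\in R$ and $t\in(0,1]$. There are measures $\nu_k$ on $\R$ and $\tilde\nu_k$ on $[0,\infty)$, of mass $\E w^2$ and depending on $k$ only through $\theta_k$, such that
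\[ x_k\T f(h_t)x_l\to\delta_{kl}\int f\,d\nu_k,\qquad x_k\T(L_t+z)^{-1}x_l\to\delta_{kl}\,m_k(z) \]
in probability, for bounded continuous $f$ and $z>0$. Here $m_k(z):=\int(s+z)^{-1}d\tilde\nu_k(s)$, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item The equation $tb_km_k(z)=1$ has a solution $z_k>0$ if and only if $1<r\theta_k<td\theta_k^2$. The solution is unique and strictly increasing in $|\theta_k|$.
\item If $z_k$ exists, $\nu_k$ has an atom of mass $-1/(t^2b_k^2m_k'(z_k))$ at $-z_k$. In all cases $\nu_k$ has no other mass on $(-\infty,0)$.
\item If $0<r\theta_k<1$, then $1/m_k(z)\ge tb_k+c(1-r\theta_k)$ for all $z>0$.
\end{enumerate}
\item Suppose $R\subset(-\sqrt d,\sqrt d)$. For every $\eps\in(0,1)$ there is $t_0\in(1-\eps,1)$ with the following property. If $x\in\R^n$ depends only on the labels and weights, then with probability at least $1-\eps-o(1)$, for all $r\in R$,
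\[ L_1\ge n^{-\eps},\qquad x\T L_1^{-1}x\le(1+\eps)\,x\T\bigl(L_{t_0}+(1-t_0)^2\bigr)^{-1}x. \]
\end{enumerate}
\end{theorem}

If $L_t(r)\ge-z/2$ with $0<z\le2$, then \eqref{eq:cont} gives
\begin{equation}\label{eq:cont2}
\pm\bigl(L_t(r)-L_t(r')\bigr)\le\frac{C|r-r'|}z\bigl(L_t(r)+z\bigr).
\end{equation}
Thus the resolvents at $r$ and $r'$ agree, as quadratic forms, up to a factor $1+O(|r-r'|/z)$ whenever this ratio is small.

Since $(r^2-1)L_1=H_1(r)+(r-r^{-1})\bar A$, Theorem \ref{thm:no} follows from parts (i) and (iii) after decreasing $\delta$ and $\eps$. We now prove the other main results, assuming Theorem \ref{thm:iso}.

\subsection{Proof of Theorem \ref{thm:out}}
Take $t=1$, and fix $z>0$ different from all the $z_k$. Let $X:=(x_1\cdots x_q)$. By \eqref{eq:L} and Lemma \ref{lem:crit}, with high probability the number of eigenvalues of $h_1$ below $-z$ equals the number of negative eigenvalues of
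\[ I-\diag(b_k)\,X\T(L_1+z)^{-1}X. \]
This matrix converges in probability to $\diag(1-b_km_k(z))$. Each $m_k$ is positive and decreases to zero. Hence the limit is invertible and has $\#\{k\in J(r):z_k>z\}$ negative entries. This proves (i) and (ii). Part (iii) follows from Theorem \ref{thm:iso}(ii), applied to a function $f$ which equals $1$ near $-z_k$ and has small support. The constants are
\begin{equation}\label{eq:formulas}
s_k=(r^2-1)z_k,\qquad\omega_k=-\frac1{b_k^2m_k'(z_k)}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:count}}
For $|r|<\sqrt d$ we have $J(r)=\{k:r\theta_k>1\}$. After splitting $R$ into finitely many compact sets, we may assume that $J=J(r)$ and $J':=\{k:0<r\theta_k<1\}$ do not depend on $r\in R$.

Fix $r\in R$. By Theorem \ref{thm:out}, with high probability $h_1(r)\le-c_r$ on a subspace of dimension $|J|$. By \eqref{eq:cont}, $h_1(r')$ is negative definite on that subspace for all $r'$ in a deterministic neighborhood of $r$. By compactness, with high probability $h_1(r)$ has at least $|J|$ negative eigenvalues for all $r\in R$.

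Let $V$ have columns $\sqrt{\alpha|\theta_k|}\,x_k$, $k\in J'$. We have $b_k\le0$ for $k\notin J\cup J'$. Thus, on the orthogonal complement of $\{x_k:k\in J\}$, the quadratic form of $h_1$ dominates that of $L_1-VV\T/|r|$. It suffices to show that this last matrix is positive definite. By Theorem \ref{thm:iso}(iii) and Lemma \ref{lem:crit}, this reduces to showing that, with high probability,
\begin{equation}\label{eq:goal}
\|V\T L_1^{-1}V\|<|r|\qquad\text{for all }r\in R.
\end{equation}

By part (ii)(c), there is $\gamma\in(0,1)$ such that $b_km_k(z)\le(1+3\gamma)^{-1}$ for all $k\in J'$, $r\in R$, $z>0$, and $t\in[1-\gamma,1]$. Choose a finite set $\mathcal V$ of unit vectors such that $\|M\|\le(1+\gamma)\max_{v\in\mathcal V}v\T Mv$ for every $|J'|\times|J'|$ matrix $M\ge0$. Take $\eps<\gamma/2$ and the corresponding $t_0$ from part (iii). Part (ii) on a finite net in $R$, together with \eqref{eq:cont2}, shows that with high probability
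\[ \bigl\|V\T(L_{t_0}+(1-t_0)^2)^{-1}V\bigr\|\le\frac{|r|}{1+2\gamma}\qquad\text{for all }r\in R. \]
Apply part (iii) to $x=Vv$ for each $v\in\mathcal V$. Since $(1+\eps)(1+\gamma)<1+2\gamma$, we obtain \eqref{eq:goal} with probability at least $1-|\mathcal V|\eps-o(1)$. As $\eps$ is arbitrary, the theorem follows.

\subsection{Proof of Theorem \ref{thm:in}}
We may assume that $\eps$ is small. Apply Theorem \ref{thm:count} to the set $\{1+\eps\le|r|\le\sqrt d-\eps\}$ with the open $\eps$-neighborhoods of the points $1/\theta_k$ in part (i) removed. Proposition \ref{prop:IB} gives (ii). The numbers of negative eigenvalues of $H(1/\theta_k\pm\eps)$ differ by the multiplicity of $\theta_k$, so the observation after Proposition \ref{prop:IB} gives (i).

\section{Least eigenvalue bounds}\label{sec:least}

In this section we prove Theorem \ref{thm:iso}(i). All estimates hold conditionally on the labels and weights, uniformly in them and in $r\in R$.

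\subsection{Adding one edge}
For $G>0$, put $u_i:=1-G_{ii}<1$, with positive and negative parts $u_i^\pm$. Let $\eps_0>0$ be a constant to be chosen. Call a vertex $i$ \emph{bad} if $u_i<-\eps_0$. Call a pair $i\ne j$ \emph{admissible} if neither vertex is bad, or if exactly one is bad and $|G_{ij}|\le\eps_0$. For $y\in\R^n$, define
\[ \rho_{ij}:=r-G_{ij},\qquad\Omega_{ij}(y):=\frac{2y_iy_j}{\rho_{ij}},\qquad\Gamma_{ij}^\pm(y):=u_j^\pm y_i^2+u_i^\pm y_j^2. \]

\begin{lemma}\label{lem:edge}
There are positive constants $K\geq2$, $\eps_0<1$, $c_0$, and $C_0$ for which the following holds. Suppose $G>0$, $\max_kG_{kk}\le K$, and $\{i,j\}$ is admissible. Then $|\rho_{ij}|\ge c_0$ and $G^{-1}+ENE\T>0$. The inverse $G'$ of this matrix satisfies, for all $x\in\R^n$ and $y=Gx$,
\begin{gather}
|x\T(G'-G)x|\le C_0(y_i^2+y_j^2),\label{eq:jump1}\\
x\T(G'-G)x\le\Omega_{ij}(y)+C_0\Gamma^-_{ij}(y)-c_0\Gamma^+_{ij}(y).\label{eq:jump2}
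\end{gather}
Moreover, $G'_{kk}\le K-1$ for every $k$ with $G_{kk}\le1+\eps_0$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_{ij}$ and $\Delta:=\rho^2-u_iu_j$. By \eqref{eq:N},
\[ N^{-1}+E\T GE=-\begin{pmatrix}u_i&\rho\\\rho&u_j\end{pmatrix},\qquad\det(I+NE\T GE)=\frac\Delta{r^2-1}. \]
Since $N$ has only one negative eigenvalue, $G^{-1}+ENE\T$ has at most one nonpositive eigenvalue. By Lemma \ref{lem:crit}, it is positive definite if $\Delta>0$, and then
\begin{equation}\label{eq:exact}
\begin{split}
x\T(G'-G)x&=\frac{2\rho y_iy_j-u_jy_i^2-u_iy_j^2}\Delta\\
&=\frac{2y_iy_j}\rho+\frac{2u_iu_jy_iy_j/\rho-u_jy_i^2-u_iy_j^2}\Delta.
\end{split}
\end{equation}
Let $r_0:=\min_R|r|$, $b:=(r_0-1)/2$, and $s:=\sqrt{|u_iu_j|}$. We require $\eps_0\le b/2$. We will use the bound
\begin{equation}\label{eq:amgm}
|2u_iu_jy_iy_j/\rho|\le\frac s{|\rho|}\bigl(|u_j|y_i^2+|u_i|y_j^2\bigr).
\end{equation}

Suppose first that neither vertex is bad. Then $s\le1$. Since $G_{ij}^2\le(1-u_i)(1-u_j)$, the Cauchy--Schwarz inequality gives
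\[ |G_{ij}|+s\le\sqrt{(1-u_i+|u_i|)(1-u_j+|u_j|)}\le1+2\eps_0. \]
Hence $|\rho|\ge s+b$, so that $b^2\le\Delta\le C$ and $s/|\rho|\le1/(1+b)$. Now \eqref{eq:exact} and \eqref{eq:amgm} give \eqref{eq:jump2}. They also give \eqref{eq:jump1} with a constant $C_1$ which does not depend on $K$ or $\eps_0$. If $G_{kk}\le1+\eps_0$, then $G_{ki}^2,G_{kj}^2\le4$, and so $G'_{kk}\le2+8C_1$. Using $r_0>1$, fix $K$ so large that
\[ K\ge3+8C_1,\qquad K\ge3+2\sqrt K/r_0+K/r_0^2. \]

Suppose next that $j$ is bad. For $\eps_0$ small in terms of $K$, we have $|\rho|\ge1$ and $1\le(|r|-\eps_0)^2-K\eps_0\le\Delta\le C$. This gives \eqref{eq:jump1}. If $u_i<0$, then \eqref{eq:jump2} again follows from \eqref{eq:amgm}. If $u_i\ge0$, it follows from
\[ |2u_iu_jy_iy_j/\rho|\le\tfrac12u_iy_j^2+2K|u_j|y_i^2. \]
Finally, let $G_{kk}\le1+\eps_0$ and $x=e_k$. Then $y_i^2\le(1+\eps_0)^2$ and $y_j^2\le(1+\eps_0)K$. The first line of \eqref{eq:exact} shows that
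\[ G'_{kk}\le1+2\sqrt K/|r|+K/r^2+C\eps_0, \]
which is at most $K-1$ for small $\eps_0$.
\end{proof}

\subsection{Averaging over the new edge}
Put $\eta:=1/100$ and
\[ \tau_p:=\frac1n\tr G^p,\qquad\bar u:=\frac1n\sum_iu_i^+\ge1-\tau_1,\qquad U:=\sum_iu_i^-. \]
We say that $G$ is \emph{regular} if
\[ G>0,\qquad\|G\|<n^\eta,\qquad\max_kG_{kk}<K,\qquad U<n^{6\eta}. \]
Regularity passes to smaller positive definite matrices.

Let $G$ be regular. Then $\|Ge_k\|^2\le\|G\|G_{kk}\le Kn^\eta$, and there are at most $Cn^{6\eta}$ bad vertices. Hence each vertex belongs to at most $Cn^{6\eta}$ inadmissible pairs, and there are at most $Cn^{12\eta}$ such pairs in all. Write $\av f$ for the sum of $p_{ij}f_{ij}$ over admissible pairs $i<j$. For every $y\in\R^n$,
\begin{align}
\bigl|\av{\Omega(y)}-r^{-1}y\T\bar Ay\bigr|&\le Cn^{-1/2+\eta}\|y\|^2,&\av{\Omega(y)^2}&\le Cn^{-1}\|y\|^4,\label{eq:A1}\\
\av{\Gamma^+(y)}&\ge(c\bar u-Cn^{-1+6\eta})\|y\|^2,&\av{\Gamma^-(y)}&\le Cn^{-1}U\|y\|^2.\label{eq:A2}
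\end{align}
For the first bound, note that $|1/\rho_{ij}-1/r|\le C|G_{ij}|$ on admissible pairs. The matrix of the quadratic form on the left therefore has Hilbert--Schmidt norm at most $Cn^{-1}(\|G\|_2+n^{6\eta}+\sqrt n)$. The other three bounds follow from $c\le np_{ij}\le C$.

Put $\xi_{ij}:=\Omega_{ij}+C_0\Gamma^-_{ij}$. If $\max_i|y_i|\le K$ and $\|y\|^2\le Kn^\eta$, then $\Gamma^-_{ij}(y)\le C$, and hence
\begin{equation}\label{eq:A3}
\bigl|\av{\xi(y)}-r^{-1}y\T\bar Ay\bigr|\le n^{-1/3},\qquad\av{\xi(y)^2}\le Cn^{-1+7\eta}.
\end{equation}

Let $z(t)$ be a deterministic, smooth, nonincreasing function on $[t_0,1]$, and let $G_t:=(L_t+z(t))^{-1}$. Between arrivals,
\begin{equation}\label{eq:flow}
\dot G=-r^{-1}G\bar AG+|\dot z|G^2.
\end{equation}
The \emph{stopped process} is $G_t$ frozen at the first time when it fails to be regular, when an inadmissible edge arrives, or when an additional stopping time of our choice occurs. An inadmissible edge is not added. If the process starts from a regular matrix, then by Lemma \ref{lem:edge} it is positive definite and bounded up to and including the stopping time. The drift of a function of $G_t$ is its derivative along \eqref{eq:flow} plus the average $\av\cdot$ of its jump. In sums over arrivals, all quantities are evaluated just before the arrival.

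\begin{lemma}\label{lem:drift}
Conditionally on a regular state at time $t_0$, each of the following holds for the stopped process with probability $1-O(n^{-\eta})$.
\begin{enumerate}[label=(\roman*)]
\item The process is not stopped by an inadmissible edge.
\item For all $t$ up to and including the stopping time,
\[ 1-\tau_1(t)\ge1-\tau_1(t_0)-2n^{-1/3}+\int_{t_0}^t(c_1\bar u-|\dot z|)\tau_2. \]
\item Let $p\ge2$ be a fixed even integer, and suppose $|\dot z|\le c_p\bar u$ before the stopping time. Then, for the same values of $t$,
\[ \tau_p(t)\le n\,\tau_p(t_0)\exp\Bigl(C_p\int_{t_0}^t(1+\tau_2)\Bigr). \]
\end{enumerate}
\end{lemma}

\begin{proof}
Inadmissible edges arrive at a rate of at most $Cn^{-1+12\eta}$, which gives (i). Summing \eqref{eq:jump2} and \eqref{eq:A1}--\eqref{eq:A2} over $x=e_k$ shows that the drift of $\tau_1$ is at most $(|\dot z|-c_1\bar u)\tau_2+n^{-1/3}$. By \eqref{eq:jump1}, its jumps are $O(n^{-1+\eta})$. The martingale part thus has predictable variation $O(n^{-1+2\eta})$, and Doob's inequality gives (ii).

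For (iii), put $M_i(s):=(G^{s+1})_{ii}$. Log-convexity in $s$ gives
\begin{equation}\label{eq:logconv}
M_i(s)M_i(s')\le M_i(0)M_i(s+s')\le KM_i(s+s').
\end{equation}
Let $\chi(u):=C_0u^--c'u^+$, where $c'\in(0,c_0]$ will be chosen. By \eqref{eq:jump2}, we have $0<G'\le G+G(X_0+X_1+X_2)G$, where
\[ X_0:=\rho_{ij}^{-1}(e_ie_j\T+e_je_i\T),\qquad X_1:=\chi(u_j)e_ie_i\T,\qquad X_2:=\chi(u_i)e_je_j\T. \]
The map $M\mapsto\tr M^p$ is monotone on positive matrices and convex on symmetric matrices. Therefore
\[ \tr(G')^p\le\frac13\sum_{l=0}^2\tr(G+3GX_lG)^p. \]
Expand each power. The term of first order in $X_l$ is $3p\tr(X_lG^{p+1})$. Each term of order $k\ge2$ has the form $3^k\tr(X_lG^{s_1+1}\cdots X_lG^{s_k+1})$, where $s_1,\dots,s_k$ are positive integers with sum $p$.

For $l=1$, the bound \eqref{eq:logconv} shows that the terms of positive order add up to at most
\[ \bigl(3p\chi(u_j)+C_p\chi(u_j)^2\bigr)M_i(p)\le\bigl(C_pu_j^--2pc'u_j^+\bigr)M_i(p), \]
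provided $c'$ is small in terms of $p$. The case $l=2$ is symmetric.

For $l=0$, a term of order $k\ge2$ is a bounded linear combination of products of $k$ entries of the matrices $G^{s_1+1},\dots,G^{s_k+1}$. Each product has equally many $(i,i)$ entries and $(j,j)$ entries. Bound the remaining entries by
\[ |(G^{s+1})_{ij}|\le\sqrt{M_i(s)M_j(s)}\le M_i(s)+M_j(s). \]
If all $k$ entries are off-diagonal, bound the product of the first two instead by $M_i(s_1)M_j(s_2)+M_j(s_1)M_i(s_2)$. Every resulting product contains both a factor $M_i$ and a factor $M_j$. By \eqref{eq:logconv}, these terms add up to at most $C_p\sum_{s=1}^{p-1}M_i(s)M_j(p-s)$. Using log-convexity once more,
\[ \av{M_i(s)M_j(p-s)}\le Cn^{-1}\tr G^{s+1}\tr G^{p-s+1}\le C\tau_2\tr G^p. \]

To average the remaining terms, apply \eqref{eq:A1}--\eqref{eq:A2} to the columns of $G^{(p+1)/2}$. The first-order term in $X_0$ cancels the contribution of $\bar A$ in \eqref{eq:flow}. The errors are at most $C_pn^{-1/2+\eta}\tr G^{p+1}\le\tr G^p$. Hence the drift of $\tr G^p$ is at most
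\[ p(|\dot z|-c_p\bar u)\tr G^{p+1}+C_p(1+\tau_2)\tr G^p. \]
It follows that $\tau_p(t)\exp(-C_p\int_{t_0}^t(1+\tau_2))$ is a nonnegative supermartingale, and the maximal inequality gives (iii).
\end{proof}

\subsection{Regularity of the resolvent}

\begin{proposition}\label{prop:reg}
There is $\delta\in(0,\eta/4]$ such that the following holds with $z_*:=n^{-\delta}$. For each $r\in R$, with probability $1-O(n^{-\eta})$, the matrix $(L_t+z_*)^{-1}$ exists and is regular for all $t\in[0,1]$.
\end{proposition}

\begin{proof}
Take $t_0=0$ and $z(t)=z_*$. The initial state $G_0=(1+z_*)^{-1}I$ is regular. Let $\mathcal M_k(t)$ be the sum of $\Omega_{ij}(Ge_k)$ over the admissible arrivals up to time $t$, minus $\int_0^t\av{\Omega(Ge_k)}$. We additionally stop when $W:=\sum_k\mathcal M_k^2/z_*$ reaches $n^{4\eta}$. By \eqref{eq:A1} and Doob's inequality, $\E\sup W\le Cn^{2\eta+\delta}$. Thus, outside an event of probability $O(n^{-\eta})$, neither $W$ nor an inadmissible edge stops the process.

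It remains to show that the three bounds defining regularity hold up to and including the stopping time. We discard further events of probability $O(n^{-\eta})$ as we go.

\emph{Step 1: the norm.} By Lemma \ref{lem:drift}(ii),
\[ f(t):=\frac{z_*}4+c_1\int_0^t\bar u\tau_2\le1-\tau_1(t)\le\bar u(t)\le1. \]
Hence $f'\ge c_1\tau_2f$, and so
\begin{equation}\label{eq:int}
\int_0^t\tau_2\le c_1^{-1}\log(4/z_*).
\end{equation}
Lemma \ref{lem:drift}(iii) with $p=400$ gives $\tr G^{400}\le Cn^2z_*^{-C}\le n^3$ if $\delta$ is small. Therefore $\|G\|<n^\eta$.

\emph{Step 2: the negative parts.} Let $Z_k(t)$ be the sum of $C_0\Gamma^-_{ij}(Ge_k)$ over the admissible arrivals, and let $Z:=\sum_kZ_k$. By \eqref{eq:jump2}, \eqref{eq:A1}, and \eqref{eq:flow},
\[ G_{kk}\le(1+z_*)^{-1}+n^{-1/3}+\mathcal M_k+Z_k. \]
Hence $u_k^-\le(\mathcal M_k-z_*/4)^++Z_k\le\mathcal M_k^2/z_*+Z_k$, and so $U\le W+Z$. By \eqref{eq:A2}, the drift of $Z$ is at most $C\tau_2U\le C\tau_2(n^{4\eta}+Z)$. Thus $(n^{4\eta}+Z)\exp(-C\int_0^t\tau_2)$ is a supermartingale, and it stays below $n^{5\eta}$ with probability at least $1-n^{-\eta}$. By \eqref{eq:int}, $U\le Cn^{5\eta}z_*^{-C}<n^{6\eta}$ if $\delta$ is small.

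\emph{Step 3: the diagonal.} Call an admissible arrival \emph{large for $k$} if $|\xi_{ij}(Ge_k)|>n^{-1/8}$. By \eqref{eq:A3}, such arrivals have rate at most $Cn^{-3/4+7\eta}$. The probability that some $k$ has two of them is therefore $O(n^{-1/2+14\eta})$. Also, the large pairs contribute at most $n^{1/8}\av{\xi^2}=o(1)$ to $\av\xi$.

Consider the compensated sum of $\xi_{ij}(Ge_k)$ over the other admissible arrivals. It has jumps of size at most $n^{-1/8}$ and predictable variation $O(n^{-1+7\eta})$. By Lemma \ref{lem:freedman} and a union bound, we may assume that it stays below $n^{-1/16}$ in absolute value for every $k$. By \eqref{eq:jump2}, \eqref{eq:A3}, and \eqref{eq:flow}, $G_{kk}$ then increases by at most $o(1)$ on any time interval with no large arrival for $k$.

So $G_{kk}\le1+o(1)$ until the large arrival, if there is one. Lemma \ref{lem:edge} gives $G_{kk}\le K-1$ just after it. From then on, $G_{kk}\le K-1+o(1)<K$.
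\end{proof}

\subsection{Proof of Theorem \ref{thm:iso}(i)}
Apply Proposition \ref{prop:reg} to the two-point set $\{\pm r_1\}$, where $r_1:=2\max_R|r|$. Since $\|\bar A\|\le C$, with high probability $\pm r_1A_t\le D_t+C$ for all $t$. Hence $H_t(r)\ge D_t/2-C$ for all $r\in R$. On the other hand, $\pm A_t\le D_t$ implies
\[ \pm(h_t(r)-h_t(r'))\le C|r-r'|(D_t+1). \]
These two bounds give \eqref{eq:cont} for $h_t$, and hence for $L_t$.

Now apply Proposition \ref{prop:reg} on a $z_*^2$-net of $R$, which has $O(n^{\eta/2})$ points. With high probability, $L_t\ge-z_*$ for all $t$ at every point of the net. Then \eqref{eq:cont2} with $z=2z_*$ gives $L_t\ge-2z_*$ on all of $R$.

\section{Calculations on the Galton--Watson tree}\label{sec:tree}

In this section we prove Theorem \ref{thm:iso}(ii). Fix $r\in R$ and $t\in(0,1]$.

\subsection{Spectral measures}
Let $T$ be the following random tree. The root $o$ has a weight with the law of $w$, all other vertices have independent size-biased weights, and a vertex of weight $w_v$ has a Poisson number of children with mean $t\alpha w_v$. Below the root, $T$ is a Galton--Watson tree with mean offspring $td$. Label its vertices by the stationary Markov chain $(P_{ab}\pi_b/\alpha)$ indexed by $T$. Write $|v|$ for the depth of $v$, and define $h_T$ from $T$ as in \eqref{eq:L}.

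The marked tree $T$ is the local limit of the graph at time $t$; see \cite{BJR}. We only need this for polynomials in $h_t$, where it is the standard first and second moment computation for weighted subgraph counts. Given the weighted tree, $\varphi_k(\sigma_o)\varphi_l(\sigma_v)$ has mean $\delta_{kl}\theta_k^{|v|}$. Hence, for each integer $p\ge0$, in probability,
\begin{equation}\label{eq:mom}
x_k\T h_t^px_l\to\delta_{kl}\E\sum_vw_ow_v(h_T^p)_{ov}\theta_k^{|v|},\qquad\frac1n\tr h_t^p\to\E(h_T^p)_{oo}.
\end{equation}
Apply Lemma \ref{lem:walk} to the matrix of absolute values of the entries of $h_t$, and pass to the limit. This shows that the sums in \eqref{eq:mom}, with all entries replaced by their absolute values, are at most $C^{p+1}\E(1+\deg o)^p$. Since $\deg o$ has all exponential moments, the limits in \eqref{eq:mom} are the moments of unique measures $\nu_k$ and $\nu_0$, which have entire Laplace transforms. The method of moments and polarization give the first limit in Theorem \ref{thm:iso}(ii).

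For nonreal $z$, let $F_k(z):=\int(s+z)^{-1}d\nu_k(s)$ and $F:=X\T(h_t+z)^{-1}X$, where $X=(x_1\cdots x_q)$. The resolvent identity gives
\[ X\T(L_t+z)^{-1}X=F\bigl(I+t\diag(b_k)F\bigr)^{-1}\longrightarrow\diag(m_k(z)), \]
where
\begin{equation}\label{eq:mF}
m_k:=\frac{F_k}{1+tb_kF_k},\qquad\text{equivalently}\qquad F_k=\frac{m_k}{1-tb_km_k}.
\end{equation}
Thus the matrix-valued spectral measure of $L_t$ with respect to $X$ converges weakly in probability to $\diag(\tilde\nu_k)$, where $\tilde\nu_k$ has transform $m_k$ and mass $\E w^2$. By Theorem \ref{thm:iso}(i), $\tilde\nu_k$ is supported on $[0,\infty)$, and the convergence extends to $z>0$. On $(0,\infty)$ we have $m_k>0$ and $m_k'<0$. So $F_k$ continues meromorphically across $(0,\infty)$ with at most one pole, and with none if $b_k\le0$. Computing the residue proves (b).

It remains to prove (a) and (c) when $r\theta_k>0$. Conjugation by $\diag((-1)^{|v|})$ changes $r$ to $-r$ in $h_T$, so $\nu_k$ depends only on $|r|$ and $|\theta_k|$. In the rest of the section we may therefore write $r,\theta_k$ for $|r|,|\theta_k|$.

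\subsection{The Green function}
Let $z\ge0$ and $z':=(r^2-1)z$. Let $h_{T,\ell}$ be the principal submatrix of $h_T$ on $\{|v|\le\ell\}$. Set $\beta_v=1$ for $|v|=\ell+1$, and define recursively
\begin{equation}\label{eq:rec}
Y_v:=\sum_{v'\text{ child of }v}\beta_{v'},\qquad\zeta_v:=\frac r{r^2+z'+Y_v},\qquad\beta_v:=1-r\zeta_v\in[0,1].
\end{equation}
Gaussian elimination in $(r^2-1)(h_{T,\ell}+z)$, from the leaves to the root, has pivots $r/\zeta_v$ for $v\ne o$ and $r^2-1+z'+Y_o$ at the root. Hence $h_{T,\ell}+z>0$, and the $(o,v)$ entry of its inverse is
\begin{equation}\label{eq:green}
g_z(v)=\frac{r^2-1}{r^2-1+z'+Y_o}\prod_{o<v'\le v}\zeta_{v'},
\end{equation}
where the product runs along the path to $v$.

The numbers $\beta_v$ decrease with $\ell$. From now on, $\beta,Y,\zeta,g_z$ denote the limits as $\ell\to\infty$, which still satisfy \eqref{eq:rec} and \eqref{eq:green}. Each $\beta_v$ is an infimum of continuous increasing functions of $z$, so it is increasing and right-continuous in $z$.

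The entries of $\exp(-\tau h_{T,\ell})$ are nonnegative and increase with $\ell$ for $\tau\ge0$. By the absolute bounds after \eqref{eq:mom},
\[ \int e^{-\tau s}d\nu_k(s)=\lim_{\ell\to\infty}\E\sum_{|v|\le\ell}w_ow_v\bigl(e^{-\tau h_{T,\ell}}\bigr)_{ov}\theta_k^{|v|}. \]
Multiply by $e^{-\tau z}$, integrate over $\tau>0$, and use monotone convergence. With $S(z,\theta):=\E\sum_vw_ow_vg_z(v)\theta^{|v|}$, we obtain
\begin{equation}\label{eq:S}
S(z,\theta_k)=\begin{cases}\int(s+z)^{-1}d\nu_k(s)&\text{if }\nu_k((-\infty,-z])=0,\\\infty&\text{otherwise.}\end{cases}
\end{equation}
In the same way, $\int(s+z)^{-1}d\nu_0(s)=\E g_z(o)$ for $z>0$.

At $z=0$ the recursion reads $\beta_v=Y_v/(r^2+Y_v)$. It is the standard recursion for the probability that the $r^2$-biased random walk started at $v$ never visits the parent of $v$; see \cite{Aid}. Lyons \cite{Lyons} proved that the $\lambda$-biased walk on a Galton--Watson tree is almost surely transient on survival if $\lambda$ is less than the mean offspring. Hence $\E\beta_v>0$ if $r^2<td$. If $r^2>td$, then $\E\beta_v\le tdr^{-2}\E\beta_v$ forces $\beta_v=0$.

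\begin{lemma}[Growth of the Green function]\label{lem:growth}
Let $\kappa:=\min(r,td/r)$. There are positive, decreasing, right-continuous functions $a_\ell$ on $[0,\infty)$ with $a_0=1$ such that
\[ a_{\ell+\ell'}\ge a_\ell a_{\ell'},\qquad(1-r^{-2})\kappa^\ell\le a_\ell(0)\le\kappa^\ell, \]
and, for $0<\theta\le1$,
\[ c_{t,z}\sum_{\ell\ge0}a_\ell(z)\theta^{\ell+1}\le S(z,\theta)\le C\sum_{\ell\ge0}a_\ell(z)\theta^\ell. \]
\end{lemma}

\begin{proof}
Consider a path $o,v_1,\dots,v_\ell,v_{\ell+1}=v$, and let $Y_i':=Y_{v_i}-\beta_{v_{i+1}}$. Let $\mathcal J_\ell$ be the tridiagonal matrix with diagonal entries $r^2+1+z'+Y_i'$, $1\le i\le\ell$, and off-diagonal entries $-r$. When we eliminate starting from the first index, all pivots are at least $r^2$. Thus $\mathcal J_\ell>0$ and $(\mathcal J_\ell^{-1})_{\ell\ell}\le r^{-2}$. Eliminating from the last index instead, and using the rank-one determinant identity, we find
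\begin{equation}\label{eq:spine}
\prod_{i=1}^\ell\zeta_{v_i}=\frac{r^\ell}{\det(\mathcal J_\ell-(1-\beta_v)e_\ell e_\ell\T)}\in\Bigl[1,\frac1{1-r^{-2}}\Bigr]\cdot\frac{r^\ell}{\det\mathcal J_\ell}.
\end{equation}
By the many-to-one formula, the expectation of a sum over $|v|=\ell+1$ equals $t\alpha(td)^\ell$ times an expectation $\hat\E$ along one path. Under $\hat\E$, the offspring numbers of $o,v_1,\dots,v_\ell$ are size-biased. The $Y_i'$ are iid, the subtree at $v$ has its usual law, and these variables and $\deg o$ are independent. Define
\[ a_\ell(z):=(tdr)^\ell\,\hat\E[1/\det\mathcal J_\ell]. \]
Monotonicity and right-continuity are inherited from $\beta$. Fischer's determinant inequality and independence give $a_{\ell+\ell'}\ge a_\ell a_{\ell'}$. The bounds on $S$ follow from \eqref{eq:green} and \eqref{eq:spine}. Indeed, the first factor in \eqref{eq:green} lies between $c_z/(1+\deg o)$ and $1$, and $\zeta_v$ lies between $c_z/\deg v$ and $1$.

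Now let $z=0$. If $\beta_v=0$ almost surely, then $\zeta_v=1/r$ and $\kappa=td/r$, so \eqref{eq:spine} gives the bounds on $a_\ell(0)$. Otherwise $\kappa=r$. Iterating the identity $\beta_v=\zeta_vY_v/r$ gives
\[ r^\ell Y_o=\sum_{|v|=\ell+1}\beta_v\prod_{i=1}^\ell\zeta_{v_i}. \]
Take expectations, apply \eqref{eq:spine}, and divide by $\E Y_o=t\alpha\E\beta_v>0$. This yields $a_\ell(0)\le r^\ell\le a_\ell(0)/(1-r^{-2})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:iso}(ii)}
By (b) and \eqref{eq:S}, the solution $z_k$ exists exactly when $S(z,\theta_k)=\infty$ for some $z>0$. The condition $1<r\theta_k<td\theta_k^2$ is equivalent to $\kappa\theta_k>1$.

If $\kappa\theta_k<1$, then Lemma \ref{lem:growth} gives $F_k(z)=S(z,\theta_k)\le C/(1-\kappa\theta_k)$ for all $z>0$. Since $\kappa\le r$, this bound and \eqref{eq:mF} also prove (c).

If $\kappa\theta_k=1$, observe that each $\theta\in(0,\theta_k)$ is the second eigenvalue of a symmetric two-community model with the same weighted tree. The previous case and \eqref{eq:S} show that $S(z,\theta)\le\E w^2/z$. Letting $\theta\uparrow\theta_k$ gives $S(z,\theta_k)<\infty$.

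If $\kappa\theta_k>1$, choose $\ell$ with $a_\ell(0)\theta_k^\ell>1$, and then $z>0$ with $a_\ell(z)\theta_k^\ell>1$. Supermultiplicativity gives $S(z,\theta_k)=\infty$.

Finally, suppose $z_k$ and $z_l$ exist and $\theta_l<\theta_k$. For $z>z_k$ we have $S(z,\theta_k)<\infty$, which forces $a_\ell(z)\theta_k^\ell\le1$ for all $\ell$. By right-continuity, this also holds at $z_k$. Hence $S(z_k,\theta_l)<\infty$, and \eqref{eq:S} gives $z_l<z_k$. This proves (a) and completes the proof of part (ii).

We will need one further consequence of the tree calculation.

\begin{lemma}\label{lem:ustar}
Suppose $R\subset(-\sqrt d,\sqrt d)$. There are $t_*<1$ and $u_*>0$ such that, for each fixed $t\in[t_*,1]$ and $z\in(0,1]$, with high probability
\[ 1-n^{-1}\tr(L_t(r)+z)^{-1}\ge2u_*\qquad\text{for all }r\in R. \]
\end{lemma}
\begin{proof}
Let $r_+:=\max_R|r|$, and choose $t_*<1$ with $t_*d>r_+^2$. Since $L_t-h_t$ has rank at most $q$, Theorem \ref{thm:iso}(i) shows that, for fixed $r$, the left-hand side converges in probability to $1-\E g_z(o)$. The variable $Y_o$ increases with $z$ and, under the natural coupling, with $t$. At $z=0$ it decreases with $|r|$. By \eqref{eq:green}, the limit is at least
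\[ 3u_*:=\E\frac{Y^*}{r_+^2-1+Y^*}, \]
where $Y^*$ is $Y_o$ at the parameters $(t,r,z)=(t_*,r_+,0)$. Transience gives $u_*>0$. A finite net and \eqref{eq:cont2} give uniformity in $r$.
\end{proof}

\section{Concentration of quadratic forms and removal of the shift}\label{sec:conc}

We now prove Theorem \ref{thm:iso}(iii). We may assume $x\ne0$. Let $\delta,z_*$ be as in Proposition \ref{prop:reg}, and let $t_*,u_*$ be as in Lemma \ref{lem:ustar}. Fix an even integer $p>2/\min(\eps,\delta)$. For a large integer $l_0$, put
\[ t_0:=1-2^{-l_0},\qquad z(t):=2z_*+(1-t)^2,\qquad G_t(r):=(L_t(r)+z(t))^{-1}. \]
We take $l_0$ so large that $t_0>\max(t_*,1-\eps)$ and $|\dot z|\le u_*\min(c_1/2,c_p)$ on $[t_0,1]$.

Let $l_1$ be the least integer with $4^{-l_1}\le z_*$. Divide $[t_0,1]$ into the intervals
\[ I_l:=[1-2^{-l},1-2^{-l-1}]\quad(l_0\le l<l_1),\qquad I_{l_1}:=[1-2^{-l_1},1]. \]
On $I_l$ we have $z\ge4^{-l-1}$ and $|\dot z|\le2^{1-l}$. Choose nested $8^{-l}$-nets $R_l\subset R$ with $|R_l|\le C8^l$. The finest net has $O(n^{3\delta/2})=o(n^\eta)$ points. We may therefore discard an event of probability $O(n^{-\eta})$ for each of its points.

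\subsection{The norm of the resolvent}
Fix $r\in R_{l_1}$, and run the stopped process from $t_0$, stopping additionally when $\bar u<u_*$. Since $z(t)\ge z_*$, Proposition \ref{prop:reg} lets us assume that $G_t$ is regular for all $t$. By Lemma \ref{lem:ustar}, we may assume that $1-\tau_1(t_0)\ge2u_*$, simultaneously in $r$. Lemma \ref{lem:drift}(ii) gives
\[ 1\ge\bar u(t)\ge2u_*-2n^{-1/3}+\frac{c_1u_*}2\int_{t_0}^t\tau_2. \]
Together with Lemma \ref{lem:drift}(i), this shows that the process is never stopped and that $\int_{t_0}^1\tau_2\le C$. Moreover, $\|G_{t_0}\|\le4^{l_0}$, so Lemma \ref{lem:drift}(iii) gives $\|G_1\|\le C_{p,l_0}n^{2/p}$.

By \eqref{eq:cont2}, this bound extends from $R_{l_1}$ to all of $R$. Since $2/p<\min(\eps,\delta)$, with high probability
\begin{equation}\label{eq:unshift}
L_1\ge n^{-\eps},\qquad L_1^{-1}\le(1+o(1))G_1\qquad\text{for all }r\in R.
\end{equation}

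\subsection{The quadratic form}
Again fix $r\in R_{l_1}$, and consider the same stopped process. Put $Q_t:=x\T G_tx$ and $y:=G_tx/\sqrt{Q_t}$. Before the stopping time, $y_i^2\le G_{ii}\le K$ and $\|y\|^2\le\|G\|\le n^\eta$. By \eqref{eq:flow} and \eqref{eq:jump2}, the increment of $\log Q_t$ over any time interval is at most the sum of the increments of
\begin{align*}
\mathcal X_t&:=\sum_{\text{arrivals}}\xi_{ij}(y)-r^{-1}\int_{t_0}^ty\T\bar Ay,\\
\mathcal Y_t&:=-c_0\sum_{\text{arrivals}}\Gamma^+_{ij}(y)+\int_{t_0}^t|\dot z|\,\|y\|^2.
\end{align*}
By \eqref{eq:A3} and Doob's inequality, $\sup_t|\mathcal X_t|\le2n^{-1/3}$ with probability $1-O(n^{-\eta})$.

Since $\Gamma^+_{ij}(y)\le2K$ and $\bar u\ge u_*$, the bound \eqref{eq:A2} gives a constant $c_*>0$, independent of $l_0$, such that
\[ \av{1-e^{-\lambda c_0\Gamma^+(y)}}\ge\av{1-e^{-c_0\Gamma^+(y)}}\ge c_*\|y\|^2\qquad\text{for all }\lambda\ge1. \]
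Take $\lambda:=c_*2^{l-1}$, which is at least $1$ if $l_0$ is large. Then $\lambda|\dot z|\le c_*$ on $I_l$, so $e^{\lambda\mathcal Y_t}$ is a supermartingale there. Hence the increment of $\mathcal Y$ over $I_l$ exceeds $2^{-l/2}$ with probability at most $\exp(-c_*2^{l/2-1})$.

We take a union bound over $l$ and $r\in R_l$. Outside an event of probability
\[ o(1)+\sum_{l\ge l_0}C8^l\exp(-c_*2^{l/2-1}), \]
the increment of $\log Q_t$ over $I_l$ is at most $2^{-l/2}+4n^{-1/3}$ for every $l$ and every $r\in R_l$. For large $l_0$, this probability is at most $\eps+o(1)$.

Now let $r\in R$ be arbitrary. By \eqref{eq:cont2}, replacing $r$ by its nearest point in $R_l$ changes $\log Q_t$ by at most $C8^{-l}4^l=C2^{-l}$ for $t\in I_l$. Summing over the $O(\log n)$ intervals gives
\[ \log\frac{Q_1}{Q_{t_0}}\le C2^{-l_0/2}+o(1)\qquad\text{for all }r\in R. \]
Finally, $G_{t_0}\le(L_{t_0}+(1-t_0)^2)^{-1}$. Combining these bounds with \eqref{eq:unshift} and taking $l_0$ large proves part (iii). The proof of Theorem \ref{thm:iso} is complete.

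\appendix
\section{Auxiliary inequalities}

Besides Doob's $L^2$ inequality and the maximal inequality for nonnegative supermartingales, we used the following standard facts.

\begin{lemma}[Freedman's inequality in continuous time; Lemma 2.1 from \cite{vdG}]\label{lem:freedman}
Let $\mathcal M$ be a martingale on $[0,1]$ with $\mathcal M_0=0$, jumps of absolute value at most $b$, and predictable variation at most $v$. Then, for $s>0$,
\[ \Prob\Bigl(\sup_t|\mathcal M_t|\ge s\Bigr)\le2\exp\Bigl(-\frac{s^2}{2(v+bs)}\Bigr). \]
\end{lemma}

\begin{lemma}[Hoffman's inequality]\label{lem:walk}
Let $M$ be a symmetric matrix with nonnegative entries and positive row sums $d_i$. Then $\sum_{i,j}(M^p)_{ij}\le\sum_id_i^p$ for every integer $p\ge0$.
\end{lemma}
\begin{proof}
For $p\le1$ there is equality. For $p\ge2$, let $(X_l)$ be the stationary Markov chain with transition probabilities $M_{ij}/d_i$ and marginal law proportional to $d_i$. The left-hand side equals $(\sum_id_i)\,\E[d_{X_1}\cdots d_{X_{p-1}}]$, and H\"older's inequality gives the claim.
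\end{proof}

\end{document}
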